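\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\D{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cC{\mathcal{C}}
\def\cW{\mathcal{W}}
\def\bP{\mathbb{P}}
\def\e{\mathbf{e}}
\def\diiv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\diag{\operatorname{diag}}
\def\law{\operatorname{law}}
\def\dK{d_{\mathrm K}}
\def\hm{^{\mathrm{hom}}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title{Compression of a continuum of space and time scales and computability of the $G$-closure\protect\footnotetext{AMS \emph{Subject Classification}. 35B27, 35K10, 74Q20, 49J45.}\protect\footnotetext{\emph{Key words and phrases}. Homogenization, up-scaling, $G$-closure, quasiconvex envelope.}}
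\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study divergence form parabolic operators whose coefficients are only bounded and measurable in space and time. We prove that every such medium can be replaced by one that is made of the same materials, in nearly the same proportions, and is constant on cells of width $h$ and duration $h^2$. Solutions and averaged fluxes change by at most $C|\log h|^{-c}$. An example shows that a power of $|\log h|$ is the best possible rate. The same rate holds for the approximation of the $G$-closure of any set of materials by pixelated composites, in the parabolic case, the elliptic case and linear elasticity. In particular the $G$-closure of finitely many materials is computable to any prescribed accuracy. These results follow from one theorem, which compresses an arbitrary number of scales into a number that is polynomial in the inverse of the tolerance. That theorem also gives a rate for the finite element approximation of the quasiconvex envelope of a general energy density, and hence its computability.
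\end{abstract}

\section{Introduction and main results}

Fix a bounded $C^2$ domain $\Omega\subset\R^n$ and a time $T>0$, and put $\Omega_T:=\Omega\times(0,T)$. For $g\in L^2(\Omega_T)$, let $u$ solve
\begin{equation}\label{pde}
\begin{cases}
\partial_tu=\diiv\big(a(x,t)\nabla u\big)+g&\text{in }\Omega_T,\\
u=0&\text{on }(\partial\Omega\times(0,T))\cup(\Omega\times\{0\}).
\end{cases}
\end{equation}
A \emph{material} is a real $n\times n$ matrix $A$ with $A\xi\cdot\xi\ge\lambda|\xi|^2$ for all $\xi$ and $|A|\le\Lambda$, where $0<\lambda\le\Lambda$ are fixed. A \emph{medium} $a$ is a measurable field of materials on $\R^{n+1}$. No periodicity, ergodicity or separation of scales is assumed.

Owhadi and Zhang \cite{OZ} showed, under a Cordes type condition, that \eqref{pde} can be reduced to a coarse grid in space and time. In their method the fine scales survive in the basis functions. We ask whether they can be removed from the medium itself. If a continuum of scales produces some macroscopic behavior, how many scales are needed to reproduce it with the same materials?

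Compactness gives a finite answer for each tolerance, but no bound. This is an obstacle in the $G$-closure problem, which asks for all the effective tensors that given materials can produce. A search through finer and finer microstructures approximates that set from inside, but one does not know when to stop.

We prove that the number of dyadic scales needed for a tolerance $\epsilon$ lies, in the worst case, between two powers of $1/\epsilon$. Subsection \ref{s:comp} states the underlying compression theorem. Subsections \ref{s:hom} and \ref{s:G} apply it to \eqref{pde} and to the $G$-closure, subsection \ref{s:opt} gives the lower bound, and subsection \ref{s:qc} treats nonconvex variational problems.

\subsection{Compression of scales.}\label{s:comp}

Let $\T:=\R^d/\Z^d$, identified with $[0,1)^d$, and fix exponents $\gamma_1,\dots,\gamma_d\in\{1,2\}$. In the parabolic case $d=n+1$ and $\gamma=(1,\dots,1,2)$. In the elliptic case $d=n$ and $\gamma=(1,\dots,1)$. Write
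\[
D_\theta z:=(\theta^{\gamma_1}z_1,\dots,\theta^{\gamma_d}z_d),\qquad [\xi]:=\max_i|\xi_i|^{1/\gamma_i}.
\]
The \emph{cells of level $k$} are the images under $D_{2^{-k}}$ of the unit cubes of the integer grid. We denote by $\D_k$ those contained in $\T$. A function \emph{has level $k$} if it is constant on each cell of level $k$. The norm of $L^2(\T)$ is written $\|\cdot\|$.

\begin{Definition}
A \emph{symbol with constant $L\ge1$} is a map $M$ from $\R^d$ to the nonnegative Hermitian $m\times m$ matrices such that $M(0)=0$, $M(-\xi)=\overline{M(\xi)}$, $M(D_\theta\xi)=M(\xi)$ for $\theta>0$, and
\begin{equation}\label{symb}
|M(\eta)-M(\xi)|\le L\,\frac{[\eta-\xi]}{[\xi]}\qquad(\xi\ne0,\ \eta\in\R^d).
\end{equation}
Its quadratic form is $q(f):=\sum_{\xi\in\Z^d}\hat f(\xi)^*M(\xi)\hat f(\xi)$.
\end{Definition}

Taking $\eta=0$ gives $|M|\le L$. Condition \eqref{symb} holds for some $L$ whenever the homogeneous map $M$ is smooth away from the origin.

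\begin{Theorem}\label{t:comp}
Let $q$ be the form of a symbol with constant $L$, and let $\Phi:\R^m\to[0,1]$ be $1$-Lipschitz. Let $0<\delta\le1$ and
\begin{equation}\label{N}
N\ge C\,m^3L\,\delta^{-8}.
\end{equation}
For every $f\in L^2(\T;\R^m)$ there is a field $f_N$ of level $N$ such that
\begin{equation}\label{comp1}
\int_\T\Phi(f_N)+q(f_N)+\frac\delta2\|f_N\|^2\le\int_\T\Phi(f)+q(f)+C\delta\big(1+\|f\|^2\big)
\end{equation}
and, for all $\xi\in\Z^d$,
\begin{equation}\label{comp2}
|\hat f_N(\xi)-\hat f(\xi)|\le C\delta\,|\xi|\,\big(\|f\|+\|f_N\|\big).
\end{equation}
In particular $f_N$ and $f$ have the same mean. The constant $C$ depends only on $d$.
\end{Theorem}

\begin{Remark}
In the applications $\Phi$ measures the violation of a pointwise constitutive law and $q$ the violation of a linear differential equation. The level $N$ does not depend on $f$. Thus $f_N$ cannot be obtained by averaging $f$, which would destroy the constitutive law. It is a new microstructure.
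\end{Remark}

\subsection{Homogenization in space and time.}\label{s:hom}

Write $\law(a|_R)$ for the distribution of the values of $a$ under normalized Lebesgue measure on $R$. Write $\dK$ for the Kantorovich distance between probability measures, that is, the supremum of the difference of their integrals over $1$-Lipschitz functions. For finitely many materials, $\law(a|_R)$ is the list of volume fractions in $R$.

Let $N\ge1$ and $h:=2^{-N}$. Cells of level $N$ have width $h$ and duration $h^2$. We call \emph{blocks} the cells of level $\lfloor N/2\rfloor$.

\begin{Theorem}\label{t:hom}
For every medium $a$ there is a medium $a_h$ of level $N$ with the following properties. On each block $R$, it depends only on $a|_R$ and takes its values in the essential range of $a|_R$. With $\epsilon:=CN^{-c}$,
\begin{equation}\label{hom1}
\dK\big(\law(a|_R),\law(a_h|_R)\big)\le\epsilon\qquad\text{for every block }R.
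\end{equation}
If $u_h$ solves \eqref{pde} with $a_h$ in place of $a$, then for all $g\in L^2(\Omega_T)$ and all Lipschitz vector fields $F$,
\begin{align}
\|u-u_h\|_{L^2(\Omega_T)}&\le\epsilon\,\|g\|_{L^2(\Omega_T)},\label{hom2}\\
\Big|\int_{\Omega_T}F\cdot(a\nabla u-a_h\nabla u_h)\Big|&\le\epsilon\,\|g\|_{L^2(\Omega_T)}\|F\|_{W^{1,\infty}(\Omega_T)}.\label{hom3}
\end{align}
\end{Theorem}

\begin{Remark}
The constants $C,c>0$ depend only on $n,\lambda,\Lambda,\Omega$ and $T$. The medium $a_h$ does not depend on $g$, $\Omega$ or $T$.
\end{Remark}

\begin{Remark}
The same proof, with the time variable deleted, applies to a time independent medium and the Dirichlet problem $-\diiv(a\nabla u)=g$. It gives a time independent $a_h$ that satisfies \eqref{hom1}--\eqref{hom3} for that problem.
\end{Remark}

\subsection{The $G$-closure.}\label{s:G}

For a medium $a$ on $\T$, the homogenized matrix of $a(x/\varepsilon,t/\varepsilon^2)$ is given by \cite{BLP}
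\begin{equation}\label{cell}
a\hm e=\int_\T a(e+\nabla\phi_e),\qquad \partial_t\phi_e=\diiv\big(a(e+\nabla\phi_e)\big)\quad\text{on }\T.
\end{equation}
For a compact set $\cC$ of materials, let $G(\cC)$ be the closure of the set of pairs $(a\hm,\law a)$, where $a$ ranges over all $\cC$-valued media on $\T$. The distance between two pairs is $|a\hm-b\hm|+\dK(\law a,\law b)$. Let $G_N(\cC)\subset G(\cC)$ be the set of pairs that come from media of level $N$.

Restricting to time independent media gives the elliptic versions of these sets. The elliptic $G(\cC)$ is the classical $G$-closure with prescribed proportions; it describes the pointwise values of all $H$-limits, periodic or not \cite{Al,Ra}.

\begin{Theorem}\label{t:G}
In both the parabolic and the elliptic case, every point of $G(\cC)$ lies within distance $CN^{-c}$ of $G_N(\cC)$. The constants $C,c>0$ depend only on $n,\lambda$ and $\Lambda$.

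Consequently there is an algorithm which, given finitely many materials with rational entries and a rational $\epsilon>0$, returns a finite set within Hausdorff distance $\epsilon$ of their $G$-closure.
\end{Theorem}

\begin{Remark}
The proof is written for a general projection operator. It also gives theorem \ref{t:G} for linear elasticity, where the materials are uniformly positive tensors on symmetric matrices.
\end{Remark}

\subsection{Optimality of the logarithmic rate.}\label{s:opt}

\begin{Theorem}\label{t:opt}
Let $n=2$. There is a compact set $\cC$ of diagonal matrices with entries in $[1/3,1]$ on the diagonal, with the following properties.
\begin{enumerate}
\item[(i)] In both the parabolic and the elliptic case, one point of $G(\cC)$ is at distance at least $cN^{-12}$ from $G_N(\cC)$ for every $N\ge1$.
\item[(ii)] For every large $N$ there is a $\cC$-valued medium $a$ such that, if a $\cC$-valued medium $a_h$ of level $N$ satisfies \eqref{hom1}--\eqref{hom3} for some $\epsilon$, then $\epsilon\ge cN^{-12}$.
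\end{enumerate}
The constant $c>0$ is absolute in (i) and depends on $\Omega$ and $T$ in (ii).
\end{Theorem}

\subsection{Quasiconvex envelopes.}\label{s:qc}

Let $1<p<\infty$ and $\Gamma\ge1$, and let $W:\R^{l\times n}\to\R$ satisfy
\begin{equation}\label{growth}
\begin{gathered}
\Gamma^{-1}|A|^p-\Gamma\le W(A)\le\Gamma(1+|A|^p),\\
|W(A)-W(A')|\le\Gamma(1+|A|+|A'|)^{p-1}|A-A'|.
\end{gathered}
\end{equation}
Its quasiconvex envelope is \cite{Da}
\[
QW(A)=\inf\Big\{\int_\T W(A+\nabla\phi):\phi\in W^{1,p}(\T;\R^l)\Big\},\qquad\T=\R^n/\Z^n.
\]
Let $Q_hW(A)$ be the infimum over the continuous piecewise affine $\phi$ on the standard simplicial grid of width $h=2^{-N}$.

\begin{Theorem}\label{t:qc}
For $|A|\le\Gamma$,
\[
0\le Q_hW(A)-QW(A)\le CN^{-c},
\]
where $C,c>0$ depend only on $l,n,p$ and $\Gamma$. In particular $QW$ is computable whenever $W$ is.
\end{Theorem}

\subsection{Literature and further remarks.}

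Numerical homogenization without scale separation usually constructs basis functions adapted to the medium. We refer to \cite{BL,MP,HMP} for elliptic equations and to \cite{OZ,LMM,SS} for coefficients that are rough in space and time. Gallistl and Peterseim \cite{GP} extract a piecewise constant tensor from such a basis and control its error by an a posteriori criterion. Shen, Xu and Zhuge \cite{SXZ} obtain rates for structured coefficients with infinitely many scales. These works do not seek a coarse medium made of the original materials.

The $G$-closure is known explicitly in special cases, the basic one being two isotropic conductors \cite{LC,Ta}; see \cite{Al,Mi} for accounts of the problem. Periodic composites are dense in it \cite{Ra}. Laminates are not, in general, as Milton showed in elasticity \cite{Mi} using \v{S}ver\'ak's example \cite{Sv}. Similarly, quasiconvexity has no local characterization \cite{Kr}, and the available error estimates concern rank-one convex envelopes \cite{DW} or particular densities \cite{Lu,Ch}. For the Tartar square, R\"uland and Tribuzio \cite{RT} proved that a small interfacial penalty $\varepsilon$ costs the energy $\exp(-|\log\varepsilon|^{1/2+o(1)})$, which is larger than every power of $\varepsilon$. We know of no earlier explicit rate, and no computability result, for general $G$-closures or general quasiconvex envelopes.

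Several tools in the proof are borrowed. Comparing a multiplier with a martingale transform by averaging over dyadic grids goes back to Petermichl \cite{Pe}. Realizing a martingale by well separated frequencies is Bourgain's transference \cite{Bo}; see also \cite{GMS}. The iteration \eqref{bell} is modeled on that of Kohn and Strang for laminates \cite{KS}, and mollifying a subsolution of a Bellman equation is a device of Krylov \cite{Ky}. The step that bounds the number of scales is lemma \ref{l:bell}, in which many weak oscillations are merged into one by superposing random translates. The example in section \ref{s:ex} uses a staircase laminate and a Burkholder function, as in \cite{BSV}, together with M\"uller's idea of testing nearly diagonal gradients against Haar functions \cite{Mu}.

We do not determine the best power of $N$. The algorithm in theorem \ref{t:G} is an exhaustive search and is not practical, and it gives no closed formula for the $G$-closure.

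\section{Proofs}

\subsection{Compression of scales.}

In this subsection $C$ depends only on $d$. We write $e_\xi(z):=e^{2\pi i\xi\cdot z}$ and $\tau_yf:=f(\cdot+y)$. The operator $\Pi_k$ averages over the cells of $\D_k$. For a cell $Q$, $f_Q$ is the restriction of $f$ to $Q$, rescaled to a function on $\T$. Fix
\begin{equation}\label{par}
K:=\lceil L/\delta\rceil,\qquad J:=\lceil m^2\delta^{-7}\rceil.
\end{equation}

\subsubsection{Splitting and assembling scales.}

For $s\in\{0,\dots,K-1\}$ put $k_0:=0$ and $k_j:=s+jK$ for $j\ge1$. Let $\Delta_j:=\Pi_{k_{j+1}}-\Pi_{k_j}$ and
\[
q^s(f):=\sum_{j\ge0}\ \sum_{Q\in\D_{k_j}}|Q|\,q\big((\Delta_jf)_Q\big).
\]
The term $j=0$ equals $q(\Pi_{k_1}f)$.

\begin{Lemma}\label{l:split}
For every $f$ there are $s$ and $y\in\T$ with $q^s(\tau_yf)\le q(f)+C\delta\|f\|^2$.
\end{Lemma}

\begin{proof}
On complex valued fields, $q^s$ is a Hermitian form with $0\le q^s(f)\le L\|f\|^2$. Averaging over translations removes the cross terms:
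\begin{equation}\label{diagonal}
\int_\T q^s(\tau_yf)\,dy=\sum_{\xi\ne0}q^s\big(\hat f(\xi)e_\xi\big).
\end{equation}
Fix $\xi\in\Z^d\setminus\{0\}$ and a unit vector $v\in\mathbb C^m$. Choose $j$ with $k_j\le\log_2[\xi]<k_{j+1}$, and let $t$ be the distance from $\log_2[\xi]$ to $\{k_1,k_2,\dots\}$. We claim that
\begin{equation}\label{wave}
|q^s(ve_\xi)-v^*M(\xi)v|\le CL2^{-t/2}.
\end{equation}

We have $\|e_\xi-\Pi_ke_\xi\|\le C[\xi]2^{-k}$, $\|\Pi_ke_\xi\|\le C2^k/[\xi]$ and $\Pi_0e_\xi=0$. Hence $\|e_\xi-\Delta_je_\xi\|\le C2^{-t}$. Since the $\Delta_i$ are mutually orthogonal projections,
\[
q^s(ve_\xi)=\sum_{Q\in\D_{k_j}}|Q|\,q\big((ve_\xi)_Q\big)+O(L2^{-t}).
\]
If $j=0$ the sum is $v^*M(\xi)v$. If $j\ge1$, then $(e_\xi)_Q$ is a constant of modulus one times the restriction of $e_{\xi'}$ to $[0,1)^d$, where $\xi':=D_{2^{-k_j}}\xi$ satisfies $[\xi']\ge2^t$. The Fourier coefficients $c_\eta$ of this restriction satisfy
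\[
\sum_\eta|c_\eta|^2=1,\qquad|c_\eta|^2\le C\prod_i(1+|\eta_i-\xi_i'|)^{-2}.
\]
By \eqref{symb} and $|M|\le L$,
\[
|M(\eta)-M(\xi')|\le2L\,2^{-t/2}[\eta-\xi']^{1/2}\le2L\,2^{-t/2}\prod_i(1+|\eta_i-\xi'_i|)^{1/2}.
\]
Summing against $|c_\eta|^2$ and using $M(\xi')=M(\xi)$ proves \eqref{wave}.

For fixed $\xi$, the average of $2^{-t/2}$ over $s$ is at most $C/K$. So the average of \eqref{diagonal} over $s$ is at most $q(f)+CLK^{-1}\|f\|^2$.
\end{proof}

For a function $\phi$ on $\T$, write $\phi^\ell:=\phi\circ D_{2^\ell}$.

\begin{Lemma}\label{l:assemble}
Let $w$ have level $k$ and let $\ell\ge k$. For each $Q\in\D_k$ let $\phi(Q)\in L^2(\T;\R^m)$ have mean zero, and put $\psi:=w+\sum_Q1_Q\,\phi(Q)^\ell$. Then $\|\psi\|^2=\|w\|^2+\sum_Q|Q|\,\|\phi(Q)\|^2$ and
\[
\Big|q(\psi)-q(w)-\sum_Q|Q|\,q(\phi(Q))\Big|\le CL\,2^{2dk-\ell/(2d+4)}\|\psi\|^2.
\]
\end{Lemma}

\begin{proof}
The identity holds because each $\phi(Q)^\ell$ has mean zero on every cell of level $\ell$. Let $M$ also denote the Fourier multiplier. If $\phi$ has mean zero, the frequencies of $\phi^\ell$ satisfy $[\xi]\ge2^\ell$, and $M\phi^\ell=(M\phi)^\ell$. By \eqref{symb},
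\[
\|M(e_\eta\phi^\ell)-e_\eta M\phi^\ell\|\le L[\eta]2^{-\ell}\|\phi\|.
\]
Let $\chi$ be a mollification of $1_Q$ at the Euclidean scale $\varepsilon:=2^{-\ell/(d+2)}$. Then $\sum_\eta|\hat\chi(\eta)|[\eta]\le C\varepsilon^{-d-1}$. The function $\chi-1_Q$ is bounded by one and supported in a union of cells of level $\ell$ with total volume at most $C\varepsilon$. Therefore
\[
\|M(1_Q\phi^\ell)-1_Q(M\phi)^\ell\|\le CL\big(\varepsilon^{1/2}+\varepsilon^{-d-1}2^{-\ell}\big)\|\phi\|\le CL2^{-\ell/(2d+4)}\|\phi\|.
\]
Put $\psi':=\sum_Q1_Q(M\phi(Q))^\ell$. Since $\sum_Q\|\phi(Q)\|\le2^{2dk}\|\psi\|$, we obtain
\[
\|M(\psi-w)-\psi'\|\le CL2^{2dk-\ell/(2d+4)}\|\psi\|.
\]
Finally $q(\psi)-q(w)=\langle\psi+w,M(\psi-w)\rangle$, while $\langle w,\psi'\rangle=0$ and $\langle\psi,\psi'\rangle=\sum_Q|Q|\,q(\phi(Q))$.
\end{proof}

\subsubsection{A Bellman function.}

Let $\cW$ be the finite dimensional space of $\R^m$-valued fields of level $K$ and mean zero. Put $\tilde q(w):=q(w)+\delta\|w\|^2$. Define $V_0:=\Phi$ and
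\begin{equation}\label{bell}
V_{j+1}(A):=\min_{w\in\cW}\Big\{\int_\T V_j(A+w)+\tilde q(w)\Big\}.
\end{equation}
The minimum exists because $\tilde q$ is coercive. By induction each $V_j$ is $1$-Lipschitz, and $0\le V_{j+1}\le V_j\le1$.

The next lemma says that $J$ steps are enough. Its error is proportional to $\|w\|^2$, so it can be summed over any number of scales.

\begin{Lemma}\label{l:bell}
There is a $1$-Lipschitz function $\Psi$ with $V_J-\delta\le\Psi\le\Phi+\delta$ such that, for all $A\in\R^m$ and $w\in\cW$,
\begin{equation}\label{jensen}
\Psi(A)\le\int_\T\Psi(A+w)+q(w)+4\delta\|w\|^2.
\end{equation}
\end{Lemma}

\begin{proof}
Let $V:=J^{-1}(V_0+\dots+V_{J-1})$, so that $V_J\le V\le\Phi$. By \eqref{bell},
\[
\int_\T V(A+w)+\tilde q(w)\ge\frac1J\sum_{j=1}^JV_j(A)\ge V(A)-\frac1J.
\]
Put $r:=\delta/\sqrt m$ and $\Psi(A):=\E\,V(A+rZ)$, where $Z$ is a standard Gaussian vector. Then $|\Psi-V|\le\delta$, and
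\begin{equation}\label{crude}
\int_\T\Psi(A+w)-\Psi(A)+\tilde q(w)\ge-\frac1J\qquad(A\in\R^m,\ w\in\cW).
\end{equation}
For unit vectors $e,e'$, Gaussian integration by parts gives
\[
|\partial_{e'}^2\partial_e\Psi(A)|=r^{-2}\big|\E\big[\partial_eV(A+rZ)\big((e'\cdot Z)^2-1\big)\big]\big|\le2r^{-2}.
\]
Fix $w\in\cW$ with $\sigma:=\|w\|>0$, and put $F(A):=\int_\T\Psi(A+w)-\Psi(A)$. Since $w$ has mean zero, Taylor's formula for $\partial_e\Psi$ shows that $F$ is Lipschitz with constant $\sigma^2/r^2$. We must prove that $F(A)+\tilde q(w)\ge-3\delta\sigma^2$.

Put $t:=\delta r^2$, so that $1/J\le\delta t^2$. If $\sigma\ge t$, the claim follows from \eqref{crude}. Otherwise choose an integer $l$ with $t^2\le l\sigma^2\le2t^2$. Let $y_1,\dots,y_l$ be independent and uniformly distributed on the vertices of the grid of level $K$, and put
\[
S_i:=\tau_{y_1}w+\dots+\tau_{y_i}w\in\cW,\qquad S_0:=0.
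\]
For each $z$, the vectors $w(z+y_i)$ are independent, centered, and distributed as the values of $w$. Hence $\E|S_i(z)|\le\sqrt2\,t$, and
\[
\E\int_\T\Psi(A+S_l)-\Psi(A)=\sum_{i=0}^{l-1}\E\int_\T F(A+S_i)\le l\big(F(A)+\sqrt2\,\delta\sigma^2\big).
\]
The form $\tilde q$ is translation invariant and $\E\,\tau_{y_i}w=0$, so $\E\,\tilde q(S_l)=l\tilde q(w)$. Apply \eqref{crude} to $S_l$, take the expectation and divide by $l$. This gives
\[
F(A)+\tilde q(w)\ge-\frac1{Jl}-\sqrt2\,\delta\sigma^2\ge-3\delta\sigma^2.\qedhere
\]
\end{proof}

\subsubsection{Proof of theorem \ref{t:comp}.}

Put $\kappa_0:=\delta/(2J+2)$. Choose $\ell\ge2K$ so that the error in lemma \ref{l:assemble} is at most $\kappa_0\|\psi\|^2$ whenever $k\le2K$. By \eqref{par} we can take $\ell\le CmL/\delta$. Thus \eqref{N} ensures $N\ge(J+1)\ell$.

We first show that for every $A$ and $0\le j\le J$ there is a field $\phi_{j,A}$ of level $j\ell$ and mean zero with
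\begin{equation}\label{realize}
\int_\T\Phi(A+\phi_{j,A})+q(\phi_{j,A})+(\delta-j\kappa_0)\|\phi_{j,A}\|^2\le V_j(A).
\end{equation}
Take $\phi_{0,A}:=0$. Given the fields for $j$, let $w$ be a minimizer in \eqref{bell}, with value $w(Q)$ on $Q\in\D_K$, and put
\[
\phi_{j+1,A}:=w+\sum_{Q\in\D_K}1_Q\,\big(\phi_{j,A+w(Q)}\big)^\ell.
\]
By lemma \ref{l:assemble} and \eqref{realize}, the left side of \eqref{realize} for $j+1$ is at most $\int_\T V_j(A+w)+\tilde q(w)=V_{j+1}(A)$.

Now take $s$ and $y$ from lemma \ref{l:split} and put $\tilde f:=\tau_yf$. For $j\ge1$ and $Q\in\D_{k_j}$, the field $(\Delta_j\tilde f)_Q$ belongs to $\cW$. Apply \eqref{jensen} to it, with $A$ the mean of $\tilde f$ on $Q$. Multiply by $|Q|$ and sum over $Q$ and $j\ge1$. The sum telescopes, and $\Pi_k\tilde f\to\tilde f$ in $L^2$. With $w:=\Pi_{k_1}\tilde f$ we obtain
\[
\int_\T\Psi(w)+q(w)\le\int_\T\Psi(\tilde f)+q^s(\tilde f)+4\delta\|f\|^2.
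\]
Lemmas \ref{l:split} and \ref{l:bell} then give
\begin{equation}\label{value}
\int_\T V_J(w)+q(w)\le\int_\T\Phi(f)+q(f)+C\delta(1+\|f\|^2).
\end{equation}
Put $\psi:=w+\sum_{Q\in\D_{k_1}}1_Q(\phi_{J,w(Q)})^\ell$. This field has level $N$. Since $k_1\le2K$, lemma \ref{l:assemble} and \eqref{realize} yield
\[
\int_\T\Phi(\psi)+q(\psi)+\frac\delta2\|\psi\|^2\le\int_\T V_J(w)+q(w)+\delta\|w\|^2.
\]
Let $y'$ be a vertex of the grid of level $N$ with $|y-y'|\le C2^{-N}$, and put $f_N:=\tau_{-y'}\psi$. Then $f_N$ has level $N$, and \eqref{comp1} follows from \eqref{value} by translation invariance.

Finally $\Pi_{k_1}(\psi-\tilde f)=0$ and $k_1\ge K$. So the Fourier coefficient of $\psi-\tilde f$ at $\xi$ is at most $C|\xi|2^{-K}\|\psi-\tilde f\|$ in modulus. Together with $|y-y'|\le C2^{-N}$ and $2^{-K}\le\delta$, this gives \eqref{comp2}. \qed

\subsection{Periodic media.}

Put $\mu:=\Lambda^2/\lambda$ and write $a=\mu(I-B)$. Then $|B|\le\kappa:=(1-\lambda^2/\Lambda^2)^{1/2}<1$. On $\T$ define
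\begin{equation}\label{P}
\cP:=-\mu\nabla(\partial_t-\mu\Delta)^{-1}\diiv,
\end{equation}
with $\cP=0$ on constants. In the elliptic case, $\cP$ is the orthogonal projection onto gradients. In elasticity, it is the orthogonal projection onto symmetrized gradients.

In each case $\cP$ is a real Fourier multiplier on $L^2(\T;\R^l)$ whose symbol is invariant under $D_\theta$, smooth away from the origin and of norm at most one. Nothing else is used in this subsection, and constants depend only on $\cP$ and $\kappa$.

By the Marcinkiewicz multiplier theorem, $\cP$ is bounded on $L^r$ for $1<r<\infty$. By interpolation, $\kappa\|\cP\|_{L^r\to L^r}\le(1+\kappa)/2$ for $r$ near $2$. For such $r$ the operators
\[
(I-\cP B)^{-1}\qquad\text{and}\qquad\cT(B):=B(I-\cP B)^{-1}
\]
are bounded on $L^r$, uniformly over the fields $|B|\le\kappa$. One checks that
\begin{equation}\label{res}
\cT(B)-\cT(B')=(I-B'\cP)^{-1}(B-B')(I-\cP B)^{-1}.
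\end{equation}
The cell problem \eqref{cell} reads $e+\nabla\phi_e=(I-\cP B)^{-1}e$, so that
\begin{equation}\label{ahom}
a\hm e=\mu\Big(e-\int_\T\cT(B)e\Big).
\end{equation}
Let $E_\rho$ be the orthogonal projection onto the frequencies $|\xi|\le1/\rho$.

\begin{Proposition}\label{p:per}
Let $0<\rho\le1/2$ and $N\ge\rho^{-C}$. For every field $|B|\le\kappa$ on $\T$ there is a field $B'$ of level $N$, with values in the essential range of $B$, such that
\[
\dK(\law B,\law B')+\big\|E_\rho\big(\cT(B)-\cT(B')\big)E_\rho\big\|_{L^2\to L^2}\le C\rho.
\]
\end{Proposition}

\begin{proof}
Choose a $\rho$-net $B_1,\dots,B_{n_1}$ of the essential range of $B$, with $n_1\le\rho^{-C}$. By \eqref{res}, rounding $B$ to this net changes $\cT(B)$ by at most $C\rho$. So we may assume that $B$ takes only these values. Let $\chi:=\e_j\in\R^{n_1}$ on $\{B=B_j\}$.

Let $\phi_1,\dots,\phi_{n_2}$ be a real orthonormal basis of the range of $E_\rho$, and put
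\[
X_i:=(I-\cP B)^{-1}\phi_i,\qquad\sigma_i:=BX_i,\qquad f:=\big((X_i,\sigma_i)_{i\le n_2},\chi\big).
\]
The field $f$ has $m\le\rho^{-C}$ components, and $\|f\|\le\rho^{-C}$. It takes its values in the closed set
\[
\mathcal K:=\bigcup_{j\le n_1}\Big\{\big((x_i,B_jx_i)_{i\le n_2},\e_j\big):x_i\in\R^l\Big\}.
\]
Put $\Phi:=\min(1,\dist(\cdot,\mathcal K))$. For any field with components labeled as those of $f$, put
\[
\mathcal Lf:=\Big(X_i-\int_\T X_i-\cP\sigma_i\Big)_{i\le n_2},\qquad q(f):=\|\mathcal Lf\|^2.
\]
The symbol of $q$ is block diagonal, so its constant does not depend on $\rho$.

Let $f_N=((X_i',\sigma_i')_i,\chi')$ be given by theorem \ref{t:comp}, with $\delta$ to be chosen. By \eqref{comp2},
\[
\|E_\rho(f_N-f)\|\le\delta\rho^{-C}(1+\|f_N\|).
\]
Since $\mathcal Lf=(\phi_i-\int_\T\phi_i)_i$ lies in the range of $E_\rho$,
\[
q(f_N)-q(f)=\|\mathcal L(f_N-f)\|^2+2\big\langle\mathcal Lf,\mathcal LE_\rho(f_N-f)\big\rangle.
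\]
As $\Phi(f)=0$, inequality \eqref{comp1} becomes
\[
\int_\T\Phi(f_N)+\|\mathcal L(f_N-f)\|^2+\frac\delta2\|f_N\|^2\le\delta\rho^{-C}(1+\|f_N\|).
\]
This first gives $\|f_N\|\le\rho^{-C}$, and then
\begin{equation}\label{small}
\int_\T\Phi(f_N)+\|\mathcal L(f_N-f)\|^2+\|E_\rho(f_N-f)\|\le\delta\rho^{-C}.
\end{equation}

On each cell of level $N$ choose a point of $\mathcal K$ nearest to the value of $f_N$. Put $B':=B_j$ on that cell, where $\e_j$ is the last component of the chosen point. Fix $r<2$ close to $2$ and put $\beta:=1/r-1/2$. The set where $\dist(f_N,\mathcal K)>1$ has measure at most $\int_\T\Phi(f_N)$, and $\dist(f_N,\mathcal K)\le|f_N|+1$. By H\"older's inequality,
\begin{equation}\label{distK}
\|\dist(f_N,\mathcal K)\|_{L^r}\le\delta^\beta\rho^{-C}.
\end{equation}
In particular $\|\sigma_i'-B'X_i'\|_{L^r}\le\delta^\beta\rho^{-C}$. Since $X_i'$ and $X_i$ have the same mean,
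\[
(I-\cP B')X_i'=\phi_i+\big(\mathcal L(f_N-f)\big)_i+\cP(\sigma_i'-B'X_i').
\]
Inverting $I-\cP B'$ on $L^r$ gives $\|\cT(B')\phi_i-\sigma_i'\|_{L^r}\le\delta^\beta\rho^{-C}$. The norm of $E_\rho$ from $L^r$ to $L^2$ is at most $\rho^{-C}$, and $\cT(B)\phi_i=\sigma_i$. So \eqref{small} yields
\[
\big\|E_\rho\big(\cT(B')-\cT(B)\big)\phi_i\big\|\le\delta^\beta\rho^{-C}.
\]
Also $\int_\T\chi'=\int_\T\chi$. By \eqref{distK}, the volume fractions of each $B_j$ in $B$ and in $B'$ differ by at most $\delta^\beta\rho^{-C}$. We conclude by taking for $\delta$ a large enough power of $\rho$. Condition \eqref{N} then holds for $N\ge\rho^{-C}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:G}]
Constants lie in the range of $E_\rho$. The rate therefore follows from \eqref{ahom} and proposition \ref{p:per} with $\rho=N^{-c}$.

Given $\epsilon$, choose $N$ with $CN^{-c}\le\epsilon/2$. For a finite set $\cC$ there are finitely many media of level $N$. For each of them the series $\cT(B)e=\sum_jB(\cP B)^je$ converges at a known geometric rate. Each term can be computed to any accuracy in $L^2$: the multiplier $\cP$ acts explicitly on trigonometric polynomials, and the product of such a polynomial with the step function $B$ has explicit Fourier coefficients and an explicit tail bound. Computing every point of $G_N(\cC)$ to accuracy $\epsilon/2$ gives the required set.
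\end{proof}

\subsection{Homogenization in space and time.}

We prove theorem \ref{t:hom}. For bounded $N$ it holds after enlarging $C$, so let $N$ be large. Let $H:=2^{-\lfloor N/2\rfloor}$ be the width of the blocks. Rescale each block to $\T$ and apply proposition \ref{p:per}, with level $\lceil N/2\rceil$ and $\rho=N^{-c}$. This defines $a_h=\mu(I-B')$ and proves \eqref{hom1}.

We use the Meyers estimate \cite[Chapter 2]{BLP}. There is $r>2$ such that, for every medium, the solution of \eqref{pde} with source $g+\diiv G$ satisfies
\begin{equation}\label{meyers}
\|\nabla u\|_{L^r(\Omega_T)}\le C\big(\|g\|_{L^2(\Omega_T)}+\|G\|_{L^r(\Omega_T)}\big).
\end{equation}
The term $g$ is reduced to a divergence by subtracting the solution of the heat equation with source $g$, whose gradient lies in $L^{2+4/n}$.

\begin{Lemma}\label{l:caloric}
Let $Z=Z_0+Z_1$ on $\T$, where $Z_0\in L^2$ solves $(\pm\partial_t-\mu\Delta)Z_0=0$ in the open unit cube. There is $\beta>0$, depending only on $r$, such that
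\[
\|Z-E_\rho Z\|\le C\rho^\beta\|Z\|_{L^r}+C\|Z_1\|.
\]
\end{Lemma}

\begin{proof}
Let $s:=\rho^{1/4}$. Take a cutoff $\chi$ that vanishes within distance $s$ of the boundary of the cube and equals one beyond distance $2s$. Interior estimates give $\|\chi Z_0\|_{H^1(\T)}\le Cs^{-2}\|Z_0\|$. Hence $\|(I-E_\rho)(\chi Z_0)\|\le C\rho^{1/2}\|Z_0\|$. Moreover $\|(1-\chi)Z\|\le Cs^{1/2-1/r}\|Z\|_{L^r}$. Now write $Z=\chi Z_0+\chi Z_1+(1-\chi)Z$.
\end{proof}

Normalize $\|g\|_{L^2}\le1$ and $\|F\|_{W^{1,\infty}}\le1$, and let $\|\varphi\|_{L^2(\Omega_T)}\le1$. Let $v$ solve the backward problem
\[
-\partial_tv-\diiv\big({}^ta_h(F+\nabla v)\big)=-\varphi,
\]
with $v=0$ on the lateral boundary and at time $T$. Put $X:=\nabla u$ and $Y:=F+\nabla v$. Both are bounded in $L^r(\Omega_T)$ by \eqref{meyers}. Testing the equation of $v$ with $u-u_h$ gives
\begin{equation}\label{dual}
\int_{\Omega_T}\varphi(u-u_h)+F\cdot(a\nabla u-a_h\nabla u_h)=\mu\int_{\Omega_T}Y\cdot(B'-B)X.
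\end{equation}
The blocks that are not contained in $\Omega_T$ cover a part of $\Omega_T$ of volume at most $CH$. They contribute at most $CH^{1-2/r}$ to the right side.

Consider a block $R\subset\Omega_T$. Let $\cP$ and $E_\rho$ act on $R$ by rescaling, and write $\|\cdot\|_{r,R}$ for the $L^r$ norm with respect to normalized measure on $R$. Put
\[
X^0:=X-\cP(BX),\qquad Y^0:=Y-\cP^*({}^tB'Y).
\]
By \eqref{res},
\begin{equation}\label{local}
\int_RY\cdot(B-B')X=\int_RY^0\cdot\big(\cT(B)-\cT(B')\big)X^0.
\end{equation}
By \eqref{P} and the equations of $u$ and $v$, in the interior of $R$ we have
\[
(\partial_t-\mu\Delta)X^0=\nabla g,\qquad(-\partial_t-\mu\Delta)\big(Y^0-F+\cP^*F\big)=-\nabla\varphi.
\]
Solve the heat equation in $R$ with source $g$ and zero data. The gradient of the solution has norm at most $CH\|g\|_{2,R}$, and $X^0$ minus this gradient is caloric. The same applies to $\varphi$ and the backward equation. Also $F-\cP^*F$ differs from a constant by at most $CH$ in $\|\cdot\|_{2,R}$. Lemma \ref{l:caloric} therefore gives
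\begin{align*}
\|X^0-E_\rho X^0\|_{2,R}&\le C\rho^\beta\|X\|_{r,R}+CH\|g\|_{2,R},\\
\|Y^0-E_\rho Y^0\|_{2,R}&\le C\rho^\beta\|Y\|_{r,R}+CH(1+\|\varphi\|_{2,R}).
\end{align*}
We may assume $\beta\le1$. By proposition \ref{p:per}, the modulus of \eqref{local} is at most
\[
C(\rho^\beta+H)\,|R|\,\big(\|X\|_{r,R}+\|g\|_{2,R}\big)\big(\|Y\|_{r,R}+\|\varphi\|_{2,R}+1\big).
\]
Summing over $R$ with H\"older's inequality bounds \eqref{dual} by $C(\rho^\beta+H^{1-2/r})\le CN^{-c}$. The choices $F=0$ and $\varphi=0$ give \eqref{hom2} and \eqref{hom3} respectively. \qed

\subsection{Quasiconvex envelopes.}

We prove theorem \ref{t:qc}. After translating $W$ and enlarging $\Gamma$, we may assume $A=0$. Let $R$ be a large number.

\paragraph{Reduction to bounded gradients.}
This step is the usual Lipschitz truncation argument. Choose $\phi$ with $\int_\T W(\nabla\phi)\le QW(0)+1/R$. Then $\|\nabla\phi\|_{L^p}\le C$. Let $G$ be the maximal function of $|\nabla\phi|$, and put $I(t):=\int_{\{G>t\}}G^p$.

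For $t\ge1$ there is a periodic $\phi_t$ with $|\nabla\phi_t|\le Ct$ and $\nabla\phi_t=\nabla\phi$ almost everywhere on $\{G\le t\}$ \cite{AF}. Since $\int_\T W(\nabla\phi_t)\ge QW(0)$, the bounds \eqref{growth} give
\[
\int_{\{G>t\}}|\nabla\phi|^p\le Ct^p|\{G>t\}|+C/R.
\]
By the maximal theorem applied to $|\nabla\phi|1_{\{|\nabla\phi|>t\}}$, the left side controls $I(2t)$. Hence, for $\theta\ge2$,
\[
I(\theta t)\le C\big(I(t)-I(\theta t)\big)+C\theta^{-p}I(\theta t)+C/R.
\]
Fix $\theta$ with $C\theta^{-p}\le1/2$. Then $I(\theta t)\le\theta'I(t)+C/R$ for some $\theta'<1$. Iterating gives $I(R)\le CR^{-\beta}$ for some $\beta\in(0,1]$. Thus $f:=\nabla\phi_R$ satisfies
\begin{equation}\label{bdd}
|f|\le CR,\qquad\int_\T W(f)\le QW(0)+CR^{-\beta}.
\end{equation}

\paragraph{Compression.}
Let $\pi$ be the nearest point projection onto the ball of radius $CR$ in \eqref{bdd}, and let $\bP$ be the orthogonal projection onto periodic gradients. For $\Theta\ge R^p$ and a large constant $C_0$, put
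\begin{gather*}
\Phi(A):=\frac{W(\pi A)+\Gamma+\Theta\min(1,|A-\pi A|)}{C_0\Theta},\\
q(w):=\frac1{C_0}\Big\|w-\int_\T w-\bP w\Big\|^2,\qquad\delta:=\frac1{\Theta R^3}.
\end{gather*}
Then $\Phi$ is $1$-Lipschitz with values in $[0,1]$. Theorem \ref{t:comp} gives a field $f'$ of mean zero and level $N':=\lceil C\delta^{-8}\rceil$ such that
\[
\int_\T W(\pi f')+\Theta\Big(\int_\T\min(1,|f'-\pi f'|)+\|f'-\bP f'\|^2\Big)+\frac{\|f'\|^2}{2R^3}\le\int_\T W(f)+\frac CR.
\]
Hence $\|f'\|\le CR^{3/2}$, and the parenthesis is at most $C/\Theta$. By H\"older's inequality, $\|f'-\pi f'\|_{L^{3/2}}\le CR^{3/2}\Theta^{-1/6}$.

It follows that $\pi f'-\bP\pi f'$ is bounded by $CR^{3/2}\Theta^{-1/6}$ in $L^{3/2}$. It is also bounded by $CR$ in $L^{2p}$. By interpolation, we can take for $\Theta$ a fixed power of $R$ such that
\[
\|\pi f'-\bP\pi f'\|_{L^p}\le R^{-p}.
\]
The step function $\pi f'$, and hence the gradient $\bP\pi f'$, has norm at most $CR2^{\sigma N'}$ in $W^{\sigma,p}$, where $\sigma:=1/(2p)$. If $N\ge2N'$, the standard finite element estimate gives a piecewise affine $\phi_h$ with
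\[
\|\nabla\phi_h-\bP\pi f'\|_{L^p}\le CR2^{-\sigma N'}\le R^{-p}.
\]
By \eqref{growth} and \eqref{bdd},
\[
\int_\T W(\nabla\phi_h)\le\int_\T W(\pi f')+C/R\le QW(0)+CR^{-\beta}.
\]
Since $N'\le R^C$, we may take $R=N^c$, which proves the rate. The number $Q_hW(A)$ is the minimum of a continuous function of finitely many variables over an explicit compact set, so it is computable when $W$ is. \qed

\section{A composite that needs many scales}\label{s:ex}

This section proves theorem \ref{t:opt}. We identify a pair $(\alpha,\beta)\in[0,2]^2$ with the material $\diag(1+\alpha,1+\beta)^{-1}$. Consider the probability measure
\[
\nu:=\frac14\,\delta_{(2,2)}+\int_1^2\big(\delta_{(r,0)}+\delta_{(0,r)}\big)\frac{dr}{r^3},
\]
whose mean is $(1,1)$. Let $\cC$ be its support.

\begin{Lemma}\label{l:lam}
The pair $(\frac12I,\nu)$ belongs to the elliptic $G$-closure of $\cC$, and hence to the parabolic one.
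\end{Lemma}

\begin{proof}
Laminating $(\alpha,\beta)$ and $(\alpha',\beta)$ with normal $\e_1$ gives the effective material whose pair is the weighted average of the two. The same holds for $(\alpha,\beta)$ and $(\alpha,\beta')$ with normal $\e_2$. The $G$-closure is stable under lamination \cite{Al,Mi}.

Take a partition of $[1,2]$. For consecutive points $s<s'$, write $(s,s)$ as an average of $(s,0)$ and $(s,s')$, and write $(s,s')$ as an average of $(0,s')$ and $(s',s')$. Starting from $(1,1)$, this defines a laminate of materials in $\cC$ with effective matrix $\frac12I$. The weight that reaches $(s,s)$ is $s^{-2}$. The weights left at $(s,0)$ and $(0,s')$ are both $s^{-3}(s'-s)+O((s'-s)^2)$. So the distribution of materials tends to $\nu$ as the partition is refined.
\end{proof}

\begin{Lemma}\label{l:rigid}
Let $b$ be a $\cC$-valued medium of level $N\ge1$ on $S\times[0,1)$, where $S:=[0,1)^2$. Let $v_1,v_2\in L^2(0,1;H^1(S))$ and $\eta\le1$. Assume that $\dK(\law b,\nu)\le\eta$ and
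\begin{equation}\label{hyp}
\sum_{i=1}^2\|\nabla v_i-b^{-1}\e_i\|_{L^2}^2\le\eta,\qquad\int_0^1\Big|\int_Sb^{-1}\,dx-2I\Big|\,dt\le\eta^{1/2}.
\end{equation}
Then $\eta\ge cN^{-12}$.
\end{Lemma}

\begin{proof}
Put $\theta:=1/(2N)$. With $\alpha\vee\beta$ and $\alpha\wedge\beta$ denoting the maximum and the minimum, define
\[
U(\alpha,\beta):=(\alpha\vee\beta)^3-3(\alpha\wedge\beta)(\alpha\vee\beta)^2-3\theta^2(\alpha\vee\beta).
\]
This function is symmetric, and Lipschitz on $[0,2]^2$ uniformly in $N$. Direct integration gives
\begin{equation}\label{gap}
\int U\,d\nu-U(1,1)=-\tfrac32\theta^2.
\end{equation}
For fixed $\beta$, $U$ equals $(\alpha-\beta)_+^3-3\theta^2(\alpha-\beta)_+$ plus an affine function of $\alpha$. Put $\iota:=(|\tau|-|\alpha-\beta|)_+$. The second difference in $\alpha$ with step $\tau$ equals $\iota$ for $(\alpha-\beta)_+$, and is at least $\iota^3$ for $(\alpha-\beta)_+^3$. Since $\iota^3-3\theta^2\iota\ge-2\theta^3$,
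\begin{equation}\label{step}
\tfrac12\big(U(\alpha+\tau,\beta)+U(\alpha-\tau,\beta)\big)\ge U(\alpha,\beta)-\theta^3.
\end{equation}

Fix a time $t$. Let $(\alpha,\beta)$ be the field on $S$ that corresponds to $b(\cdot,t)$. Put $\omega:=\sum_i|\nabla v_i-b^{-1}\e_i|$ and $\epsilon(t):=\int_S\omega\,dx$. Bisect $S$ alternately in $x_1$ and in $x_2$. After $2N$ bisections, $(\alpha,\beta)$ is constant on each piece.

Consider a rectangle $P$ of width $w$ that is bisected in $x_1$. The means of $(\alpha,\beta)$ on its two halves differ from the mean on $P$ by $\pm(\tau,\tau')$. We claim that for $0<s\le1$,
\begin{equation}\label{haar}
|\tau'|\le Cs+\frac C{s|P|}\int_P\omega.
\end{equation}
Take a cutoff $\chi(x_2)$ that vanishes on the horizontal sides of $P$, equals one outside a fraction $s$ of $P$, and satisfies $|\chi'|\le C/(sw)$. Inserting $\chi$ in the two means of $\beta$ costs $Cs$. Replacing $1+\beta$ by $\partial_2v_2$ costs $C|P|^{-1}\int_P\omega$. After an integration by parts in $x_2$, what remains is at most
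\[
\frac C{|P|}\int_{P_-}|\chi'|\,\big|v_2(x+\tfrac w2\e_1)-v_2(x)\big|\,dx\le\frac C{s|P|}\int_P|\partial_1v_2|,
\]
where $P_-$ is the left half of $P$. Since $|\partial_1v_2|\le\omega$, this proves \eqref{haar}. The same argument, with the indices exchanged, applies to bisections in $x_2$.

Choose $s:=\min(1,\epsilon(t)^{1/2})$, letting $s\to0$ if $\epsilon(t)=0$, and recall that $|\tau'|\le2$. At each stage the average of $|\tau'|$ over the rectangles is then at most $C\epsilon(t)^{1/2}$. Summing \eqref{step} over the $2N$ stages gives
\[
\int_SU(\alpha,\beta)\,dx\ge U\Big(\int_S\alpha,\int_S\beta\Big)-2N\theta^3-CN\epsilon(t)^{1/2}.
\]
Integrate in $t$ and use the hypotheses. Since $2N\theta^3=\theta^2$, we obtain
\[
\int U\,d\nu\ge U(1,1)-\theta^2-CN\eta^{1/4}.
\]
By \eqref{gap}, $\theta^2\le CN\eta^{1/4}$, which is the claim.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:opt} (i)]
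Let $b$ be a $\cC$-valued medium of level $N$, possibly time dependent, with $(b\hm,\law b)$ at distance $\eta$ from $(\frac12I,\nu)$. Let $v_i:=2x_i+\phi_{2\e_i}$ be given by \eqref{cell}, and put $J_i:=b\nabla v_i$. Then $\int_\T J_i=\e_i+O(\eta)$. Testing the cell problem with its solution gives $\int_\T J_i\cdot\nabla v_i=2\e_i\cdot\int_\T J_i$. Hence
\begin{align*}
\int_\T(J_i-\e_i)\cdot b^{-1}(J_i-\e_i)&=\int_\T\big(J_i\cdot\nabla v_i-2\e_i\cdot\nabla v_i+\e_i\cdot b^{-1}\e_i\big)\\
&=2-4+2+O(\eta).
\end{align*}
This is the first bound in \eqref{hyp}, with $C\eta$ in place of $\eta$. The second follows from it, because $\int_S\nabla v_i\,dx=2\e_i$ at each time. Lemmas \ref{l:lam} and \ref{l:rigid} give the result.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:opt} (ii)]
Fix a cell $R_0$ whose closure lies in $\Omega_T$. Choose $u_i^0\in C_c^\infty(\Omega_T)$ equal to $2x_i$ on a neighborhood of $\overline{R_0}$, and put $g_i:=\partial_tu_i^0-\frac12\Delta u_i^0$. Choose a smooth $\chi\ge0$, compactly supported in that neighborhood and equal to one on $R_0$.

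By lemma \ref{l:lam} there is a periodic time independent medium whose pair is within $2^{-N/2}$ of $(\frac12I,\nu)$. Let $a$ be this medium, rescaled to a very small dyadic period. Let $a_h$ and $\epsilon$ be as in the statement, and put $\eta:=\epsilon+2^{-N/2}$. We may assume $\eta\le1$.

Let $v_i$ be the solution for $a_h$ with source $g_i$, and put $w_i:=v_i-u_i^0$ and $J_i:=a_h\nabla v_i$. If the period is small enough, periodic homogenization and \eqref{hom1}--\eqref{hom3} give
\[
\|w_i\|_{L^2}+\Big|\int\chi(J_i\cdot\e_i-1)\Big|+\Big|\int\chi(\e_i\cdot a_h^{-1}\e_i-2)\Big|+\dK\big(\law(a_h|_{R_0}),\nu\big)\le C\eta.
\]
On the support of $\chi$ we have $\partial_tw_i=\diiv J_i$. Testing with $\chi w_i$ gives $\int\chi J_i\cdot\nabla w_i=O(\eta)$. An integration by parts gives $\int\chi\,\e_i\cdot\nabla w_i=O(\eta)$. As in part (i), it follows that
\[
\int\chi\,(J_i-\e_i)\cdot a_h^{-1}(J_i-\e_i)=O(\eta).
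\]
After rescaling $R_0$ to the unit cube, this is the first bound in \eqref{hyp}, with $C\eta$ in place of $\eta$. For the second, take a cutoff in $S$ that equals one outside a boundary layer of width $\eta^{1/2}$, and integrate $\nabla w_i$ by parts against it. At each time,
\[
\Big|\int_S(a_h^{-1}\e_i-2\e_i)\,dx\Big|\le C\eta^{1/2}+\int_S|a_h^{-1}\e_i-\nabla v_i|\,dx+C\eta^{-1/2}\int_S|w_i|\,dx.
\]
The time integral of the right side is at most $C\eta^{1/2}$. Lemma \ref{l:rigid} gives $\eta\ge cN^{-12}$, and hence $\epsilon\ge\frac c2N^{-12}$ for large $N$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AF} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.} 86, 1984.
\bibitem{Al} G. Allaire. \emph{Shape Optimization by the Homogenization Method}. Springer, 2002.
\bibitem{BL} I. Babu\v{s}ka and R. Lipton. Optimal local approximation spaces for generalized finite element methods with application to multiscale problems. \emph{Multiscale Model. Simul.} 9, 2011.
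\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou. \emph{Asymptotic Analysis for Periodic Structures}. North-Holland, 1978.
\bibitem{BSV} N. Boros, L. Sz\'ekelyhidi Jr. and A. Volberg. Laminates meet Burkholder functions. \emph{J. Math. Pures Appl.} 100, 2013.
\bibitem{Bo} J. Bourgain. Some remarks on Banach spaces in which martingale difference sequences are unconditional. \emph{Ark. Mat.} 21, 1983.
\bibitem{Ch} M. Chipot. The appearance of microstructures in problems with incompatible wells and their numerical approach. \emph{Numer. Math.} 83, 1999.
\bibitem{Da} B. Dacorogna. \emph{Direct Methods in the Calculus of Variations}. Second edition, Springer, 2008.
\bibitem{DW} G. Dolzmann and N. Walkington. Estimates for numerical approximations of rank one convex envelopes. \emph{Numer. Math.} 85, 2000.
\bibitem{GP} D. Gallistl and D. Peterseim. Computation of quasi-local effective diffusion tensors and connections to the mathematical theory of homogenization. \emph{Multiscale Model. Simul.} 15, 2017.
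\bibitem{GMS} S. Geiss, S. Montgomery-Smith and E. Saksman. On singular integral and martingale transforms. \emph{Trans. Amer. Math. Soc.} 362, 2010.
\bibitem{HMP} M. Hauck, C. Ma and D. Peterseim. Local approximation of $A$-harmonic functions and the super-localization conjecture. arXiv:2610.25230.
\bibitem{KS} R. V. Kohn and G. Strang. Optimal design and relaxation of variational problems, I--III. \emph{Comm. Pure Appl. Math.} 39, 1986.
\bibitem{Kr} J. Kristensen. On the non-locality of quasiconvexity. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16, 1999.
\bibitem{Ky} N. V. Krylov. On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients. \emph{Probab. Theory Related Fields} 117, 2000.
\bibitem{LMM} P. Ljung, R. Maier and A. M{\aa}lqvist. A space-time multiscale method for parabolic problems. arXiv:2109.06647.
\bibitem{LC} K. A. Lurie and A. V. Cherkaev. Exact estimates of conductivity of composites formed by two isotropically conducting media taken in prescribed proportion. \emph{Proc. Roy. Soc. Edinburgh A} 99, 1984.
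\bibitem{Lu} M. Luskin. On the computation of crystalline microstructure. \emph{Acta Numer.} 5, 1996.
\bibitem{MP} A. M{\aa}lqvist and D. Peterseim. Localization of elliptic multiscale problems. \emph{Math. Comp.} 83, 2014.
\bibitem{Mi} G. W. Milton. \emph{The Theory of Composites}. Cambridge University Press, 2002.
\bibitem{Mu} S. M\"uller. Rank-one convexity implies quasiconvexity on diagonal matrices. \emph{Internat. Math. Res. Notices}, 1999.
\bibitem{OZ} H. Owhadi and L. Zhang. Homogenization of parabolic equations with a continuum of space and time scales. arXiv:math/0512504.
\bibitem{Pe} S. Petermichl. Dyadic shifts and a logarithmic estimate for Hankel operators with matrix symbol. \emph{C. R. Acad. Sci. Paris} 330, 2000.
\bibitem{Ra} U. Raitums. On the local representation of $G$-closure. \emph{Arch. Ration. Mech. Anal.} 158, 2001.
\bibitem{RT} A. R\"uland and A. Tribuzio. On the energy scaling behaviour of a singularly perturbed Tartar square. \emph{Arch. Ration. Mech. Anal.} 243, 2022.
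\bibitem{SS} J. Schleu{\ss} and K. Smetana. Optimal local approximation spaces for parabolic problems. arXiv:2012.02759.
\bibitem{SXZ} Z. Shen, Y. Xu and J. Zhuge. Quantitative homogenization of elliptic equations with infinitely many scales. arXiv:2605.02561.
\bibitem{Sv} V. \v{S}ver\'ak. Rank-one convexity does not imply quasiconvexity. \emph{Proc. Roy. Soc. Edinburgh A} 120, 1992.
\bibitem{Ta} L. Tartar. Estimations fines des coefficients homog\'en\'eis\'es. In \emph{Ennio De Giorgi Colloquium}, Pitman, 1985.
\end{thebibliography}

\end{document}
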